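# The free energy of the dilute Bose gas to second order, from zero temperature through the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove matching upper and lower bounds on the free energy of the three-dimensional dilute Bose gas in the thermodynamic limit. They resolve the Bogoliubov correction uniformly for $0\le T\le C\rho^{2/3}$. The interaction is any repulsive radial potential of finite range, including hard spheres. At temperatures comparable to the critical one, the correction is $-\frac{16\sqrt\pi}{3}T(\mathfrak a\rho_0)^{3/2}$, where $\mathfrak a$ is the scattering length and $\rho_0$ is the condensate density of the ideal gas.

## 1. Introduction and result

Fix $C_0\ge1$. Let $V:\mathbb R^3\to[0,\infty]$ be measurable and radial, with scattering length $\mathfrak a>0$ and support in $\{|x|\le C_0\mathfrak a\}$. Let $f(\rho,T)$ be the free energy per unit volume, in the thermodynamic limit, of bosons with Hamiltonian
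$$H_N=\sum_i-\Delta_i+\sum_{i<j}V(x_i-x_j).$$
Write $Y=\rho\mathfrak a^3$, $\beta=1/T$ and $\bar dp=(2\pi)^{-3}dp$. The ideal gas has free energy
$$f_0=\sup_{\mu\le0}\Big\{\mu\rho+T\int\log(1-e^{-\beta(p^2-\mu)})\,\bar dp\Big\},$$
with maximizer $\mu_0$. Its critical density is $\rho_c=\zeta(3/2)(T/4\pi)^{3/2}$, and we put $\rho_0=(\rho-\rho_c)_+$.

### Previous results

*Low temperatures.* Put
$$f_{\rm LHY}=4\pi\mathfrak a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt Y\Big)+T\int\log\big(1-e^{-\beta\sqrt{p^4+16\pi\mathfrak a\rho p^2}}\big)\,\bar dp .$$
Extending [2, 4], Fournais, Junge, Girardot, Morin, Olivieri and Triay [1] proved the following. If $V$ is non-increasing, $\eta>0$ is sufficiently small, $0<\nu<\eta/3$ and $Y$ is small, then
$$f\ge f_{\rm LHY}-C(\rho\mathfrak a)^{5/2}Y^{\eta/4}\qquad\text{for }0\le T\le\rho\mathfrak aY^{-\nu}.\tag{1}$$
This range lies far below the critical temperature, which is of order $\rho\mathfrak aY^{-1/3}$.

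A matching upper bound is known for potentials without a hard core [3]; see [6] for $T=0$. For hard cores, Basti, Brooks, Cenatiempo, Olgiati and Schlein [5] recently proved it at $T=0$, with error $(\rho\mathfrak a)^{5/2}Y^\delta$ for a small $\delta>0$. They also allow non-radial potentials.

*Temperatures of order $\rho^{2/3}$.* Here the known expansion is
$$f=f_0+4\pi\mathfrak a(2\rho^2-\rho_0^2)+o(\mathfrak a\rho^2).$$
The lower bound is due to Seiringer [7]. The upper bound is due to Yin [8] for bounded potentials, and to Basti, Boccato, Cenatiempo and Deuchert [9] for $V\in L^3$, with error $\mathfrak a\rho^2Y^{1/7}$. The next term has size $\mathfrak a\rho^2Y^{1/6}$. Upper bounds containing its analogue are known in the Gross–Pitaevskii limit [10].

### The new result

Define
$$I(x)=\frac{512\sqrt\pi}{15}x^{5/2}+\int\Big[T\log\frac{1-e^{-\beta\sqrt{p^4+16\pi xp^2}}}{1-e^{-\beta p^2}}-\frac{8\pi x}{e^{\beta p^2}-1}\Big]\bar dp,$$
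$$f_{\rm LY}=f_0+4\pi\mathfrak a(2\rho^2-\rho_0^2)+I(\mathfrak a\rho_0).$$
To the accuracy considered here, this is the prediction of Lee and Yang [11], with the Lee–Huang–Yang zero-point energy included.

**Theorem.** *There is a universal $\kappa>0$ such that, for every $V$ as above, all sufficiently small $Y$ and all $0\le T\le C_0\rho^{2/3}$,*
$$\boxed{\;|f-f_{\rm LY}|\le C\,(T+\rho\mathfrak a)(\rho\mathfrak a)^{3/2}\,Y^\kappa.\;}\tag{2}$$
*More precisely, with $\theta=1+T/(\rho\mathfrak a)$:*

**(a)** $f\le f_{\rm LY}+C(T+\rho\mathfrak a)(\rho\mathfrak a)^{3/2}\,\theta^{1/3}Y^{1/6}|\log Y|$.

**(b)** *For each $\nu>0$, if $T\ge\rho\mathfrak aY^{-\nu}$, then* $f\ge f_{\rm LY}-CT(\rho\mathfrak a)^{3/2}\,\theta^{-1/10}|\log Y|^{12}$.

**(c)** *For $\eta,\nu,T$ as in (1), and without any monotonicity assumption,* $|f-f_{\rm LHY}|\le C(\rho\mathfrak a)^{5/2}Y^{\eta/4}$.

*The constants and the smallness condition on $Y$ depend only on $C_0$, and on $\nu,\eta$ where these occur.*

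In particular, for $T$ comparable to $\rho^{2/3}$, whether below, at or above the critical temperature,
$$f=f_0+4\pi\mathfrak a(2\rho^2-\rho_0^2)-\frac{16\sqrt\pi}{3}T(\mathfrak a\rho_0)^{3/2}+O\big(\mathfrak a\rho^2Y^{1/5}|\log Y|^{12}\big).\tag{3}$$

To my knowledge, both inequalities in (3) are new for every potential, and the positive-temperature upper bound is new for hard cores. Part (c) contains (1), removes its monotonicity hypothesis, and makes it two-sided.

Passing from $f_{\rm LHY}$ to $f_{\rm LY}$ is necessary. By (a) and (7) below, (1) is false at $T=\rho\mathfrak aY^{-\nu}$ when $1/5<\nu<1/3$.

Parts (a) and (b) are proved independently of [1]. The lower bound in (c) uses (1) for hard spheres and inherits its exponent.

The upper bound rests on a comparison principle: moving the potential inwards at fixed scattering length essentially lowers the free energy (Sections 2–4). For (b) we reduce to a classical field theory, without localizing to boxes and without an a priori condensation estimate (Sections 5–6).

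### Conventions

We set $\mathfrak a=1$, so that $Y=\rho$, and write
$$\ell=|\log\rho|,\qquad\tau=T+\rho .$$
We may assume $T>0$, because $(1-\varepsilon)f(\rho,0)-C\varepsilon^{-3/2}T^{5/2}\le f(\rho,T)\le f(\rho,0)$ for $0<\varepsilon<1$.

We work on a torus of integer side $L$, taken large after all other parameters are fixed. For a potential $v$ let $\mathcal H=H-\mu\mathcal N$ on Fock space, and let $p_L(v)=TL^{-3}\log\operatorname{Tr}e^{-\beta\mathcal H}$. We use the standard independence of boundary conditions and equivalence of ensembles [12]:
$$f=\sup_\mu\,(\mu\rho-p(\mu)),\qquad p=\lim_Lp_L .$$

Unbounded potentials are defined by quadratic forms. Under increasing limits of potentials, scattering lengths converge, and so do finite-volume pressures when they are finite.

For bounded $v$, let $1-\omega$ be the scattering solution and $g=v(1-\omega)$. Then [13, App. C]
$$0\le\omega\le1,\qquad\hat\omega=\frac{\hat g}{2p^2},\qquad\int g=8\pi\mathfrak a(v).$$

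### Elementary estimates

Let $n(y)=(e^{\beta y}-1)^{-1}$. For $B\ge-p^2/4$ put $E=\sqrt{p^4+2Bp^2}$ and
$$\gamma=\frac{p^2+B}{E}\big(n(E)+\tfrac12\big)-\tfrac12,\qquad\alpha=-\frac BE\big(n(E)+\tfrac12\big),$$
$$J(p,B)=\frac12\Big(E-p^2-B+\frac{B^2}{2p^2}\Big)+T\log\frac{1-e^{-\beta E}}{1-e^{-\beta p^2}}-Bn(p^2).$$
The usual Lee–Huang–Yang integral gives $I(x)=\int J(p,8\pi x)\,\bar dp$. Also $J(p,0)=0$ and
$$\partial_BJ=\gamma-n(p^2)+\alpha+\frac B{2p^2}=\Big[\frac{p^2}En(E)-n(p^2)\Big]+\frac12\Big[\frac{p^2}E-1+\frac B{p^2}\Big].$$
Since $n(y)\le T/y$ and $|(n(y)/y)'|\le2T/y^3$, the first bracket is at most $2T|B|/E^2$ in modulus, and $|B|n(E)/E\le T|B|/E^2$. Hence, for $|B|\le Cx$,
$$|\partial_BJ|+|\gamma-n(p^2)|+\Big|\alpha+\frac B{2p^2}\Big|\le\frac{C(T+x)x}{p^2(p^2+x)}.\tag{4}$$
Integrating over $p$,
$$|I'(x)|\le C(T+x)\sqrt x.\tag{5}$$

Now let $0\le B\le CT$. The partial fraction expansion of $\coth$ gives
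$$\partial_BJ=\frac B{2p^2}-2BT\sum_{y\in2\pi T\mathbb Z}\frac{p^4}{(y^2+E^2)(y^2+p^4)}.$$
The term $y=0$ integrates to $-T\sqrt{2B}/(4\pi)$. The rest is $O(B/p^2)$ for $p^2\le T$, and $O(TB/p^4)$ for $p^2\ge T$ by (4). Thus
$$I(x)=-\tfrac{16\sqrt\pi}3Tx^{3/2}+O(T^{1/2}x^2)\qquad(x\le T).\tag{6}$$

Finally, for $\rho\ge\rho_c$ we have $f_{\rm LHY}=f_0+4\pi\rho^2+8\pi\rho\rho_c+I(\rho)$. So (5) gives
$$f_{\rm LY}-f_{\rm LHY}=-4\pi\rho_c^2+O(\rho_c\tau\sqrt\rho)=O(\tau^3).\tag{7}$$

## 2. A comparison principle

In this section all potentials are bounded, nonnegative, radial and compactly supported, and
$$\mu\le40\pi\rho,\qquad T\le C_0\rho^{2/3}\le1 .$$
Brackets denote the Gibbs state $Z^{-1}e^{-\beta\mathcal H}$. For $X=(x_1,\dots,x_k)$ put
$$a(X)=a(x_1)\cdots a(x_k),\qquad u(X)=\langle a(X)^*a(X)\rangle^{1/2}.$$
Let $N_\square$ be the number of particles in a unit cube. Put $m_k=C_k\langle(N_\square+1)^k\rangle$, where $C_k$ is a sufficiently large constant.

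The first lemma is a positive-temperature version of the Hoffmann-Ostenhof subsolution inequality [14].

**Lemma 1.** *Suppose $\operatorname{Tr}e^{-\beta(\mathcal H-\varepsilon\mathcal N)}<\infty$ for some $\varepsilon>0$. Then $u\in H^1$ and $u^2\le e^{k\beta\mu}m_k$. For every $\delta>0$, in the weak sense,*
$$H_ku\le\big(2k\mu+2T\log(m_k/\delta^2)\big)u+2T\delta.\tag{8}$$
*For $k=2$, $u$ depends only on $x=x_1-x_2$. Its spherical root mean square $\bar u$ satisfies (8) on $|x|<L/2$, with $H_2$ replaced by $-2\Delta+v$.*

*Proof.* Let $A(X)=Z^{-1/2}a(X)e^{-\beta\mathcal H/2}$. Since $v$ is bounded and all moments of $\mathcal H$ and $\mathcal N$ are finite, $A$ is an $H^2$ function with values in the Hilbert–Schmidt operators. Its norm is $u$. The commutation relations give
$$(H_k-k\mu+W_X)A=\mathcal LA,\qquad\mathcal LA:=A\mathcal H-\mathcal HA .$$
Here $H_k$ acts on $X$, and $W_X\ge0$ is the interaction of $x_1,\dots,x_k$ with the remaining particles. Jensen's inequality for the self-adjoint operator $\mathcal L$ yields
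$$\operatorname{Re}\langle A,(H_k-k\mu)A\rangle\le2Tu^2\log\frac G{u^2},\tag{9}$$
where
$$G=\|e^{\beta\mathcal L/4}A\|^2=Z^{-1}\|e^{-\beta\mathcal H/4}a(X)e^{-\beta\mathcal H/4}\|_{\rm HS}^2.$$

Let $a_t(X)=\prod_ia(h_t(\cdot-x_i))$, where $h_t$ is the heat kernel. Dropping all interactions of the first $k$ particles in the Feynman–Kac formula gives the following inequality between integral kernels:
$$0\le a(X)e^{-t\mathcal H}\le e^{kt\mu}e^{-t\mathcal H}a_t(X).$$
Therefore
$$G\le e^{k\beta\mu/2}\langle a_{\beta/4}a_{\beta/4}^*\rangle,\qquad u^2\le e^{k\beta\mu}\langle a_{\beta/2}a_{\beta/2}^*\rangle .$$

For $t\ge1/4$, decomposing into unit cubes gives $\sum_\square\|h_t(\cdot-x)1_\square\|_2\le C$. For $f_i$ supported in $\square_i$ we have
$$\prod_i a(f_i)\prod_i a^*(f_i)\le\prod_i\|f_i\|_2^2\,(N_{\square_i}+k).$$
The triangle inequality, Hölder's inequality and translation invariance now give $\langle a_ta_t^*\rangle\le m_k$.

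Insert this in (9) and use $u\log(\delta^2/u^2)\le\delta$. Then apply Kato's inequality
$$\Delta\sqrt{u^2+\varepsilon^2}\ge\frac{\operatorname{Re}\langle A,\Delta A\rangle}{\sqrt{u^2+\varepsilon^2}}$$
and let $\varepsilon\to0$ to obtain (8). For $\bar u$, apply Kato's inequality instead to $(A(Ox_1,Ox_2))_{O\in SO(3)}$, regarded as an $L^2(SO(3);{\rm HS})$-valued function. ∎

Only crude moment bounds are needed, because $m_k$ appears inside a logarithm.

**Lemma 2.** *For small $\rho$, the hypothesis of Lemma 1 holds in each of the following cases.*

*(i) $v\ge\rho^21_{|x|\le2}$. Then $m_2\le C\rho^{-4}$.*

*(ii) $v$ is supported in $|x|\le C_0$ and $\mathfrak a(v)\ge1/2$. Then $m_2\le C$.*

*Proof.* (i) We have
$$\mathcal H\ge d\Gamma(1-\Delta)+\frac{\rho^2}4\sum_\square N_\square^2-C\rho^{-2}L^3.$$
If $S$ is the entropy of the Gibbs state, then $\langle\mathcal H\rangle-TS\le0$ and $\langle d\Gamma(1-\Delta)\rangle-TS\ge-CL^3$. The claim follows.

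(ii) Consider a Neumann cube of side $6C_0$, a point $y$ in its middle third, and a function $f$ on the cube with mean $\bar f$. Let $\zeta$ be a cutoff supported in the cube and equal to $1$ on $B(y,C_0)$. Use $\bar f+\zeta(f-\bar f)$ as a trial function for the scattering length. With Poincaré's inequality this gives $-\Delta+v(\cdot-y)\ge c$.

The two-particle Hamiltonian in the cube is therefore at least $-\Delta_y+c1_{\text{middle third}}\ge c'>0$. Grouping particles in pairs, $n$ particles in a union of $j$ such cubes have energy at least $c(n-j)$. For small $\rho$ this implies the hypothesis of Lemma 1.

Choose $0\le\chi\le1$ equal to $1$ on a cube of side $r$, supported in a cube of side $2r$, with $|\nabla\chi|\le C/r$. Let $F=\prod_{i\le k}\chi(x_i)$ with $k\ge Cr^3$. Then $H_k\ge ck$ on functions supported in $\operatorname{supp}F$. Testing (8) against $F^2u$, with $\delta^2=m_k$, gives
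$$ck\int F^2u^2\le\int|\nabla F|^2u^2+2k\mu_+\int F^2u^2+2T\sqrt{m_k}\int F^2u .$$
Put $\Sigma=d\Gamma(\chi^2)$. Then
$$\tfrac12\langle\Sigma^k\rangle-C_k\le\int F^2u^2\le\langle\Sigma^k\rangle,\qquad m_k\le C_k\langle\Sigma^k+1\rangle,\qquad\int|\nabla F|^2u^2\le\frac{Ck}{r^2}\langle\Sigma^k\rangle .$$
For the last bound, cover $\operatorname{supp}\chi$ by eight translates of the smaller cube and use Hölder's inequality. Consequently
$$c\langle\Sigma^k\rangle\le C_k+\big(Cr^{-2}+C_k(\mu_++T)\big)\langle\Sigma^k\rangle .$$
Fix $r$ large, then fix $k$, and then take $\rho$ small. This gives $\langle\Sigma^k\rangle\le C$. ∎

From now on let $\mathcal E=C_1\tau\ell$, with $C_1$ a sufficiently large constant.

**Proposition 3.** *Let $0<2r_0\le b$ and $\mathcal Eb^2\le1/2$. Let $v_0,w_1,w_2$ be supported in $|x|\le b$, with $w_1$ supported in $|x|\le r_0$ and $w_2\ne0$ supported in $|x|\ge r_0$. Suppose*
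$$\mathfrak a(v_0+w_2)\ge(1+\mathcal Eb^2)\,\mathfrak a(v_0+w_1).$$
*Suppose also that either $v_0\ge\rho^21_{|x|\le2}$, or all three potentials are supported in $|x|\le C_0$ and $\mathfrak a(v_0+w_2)\ge3/4$. Then*
$$p_L(v_0+w_1)\ge p_L(v_0+w_2)-\rho^4 .$$

*Proof.* On $B_b$ with Dirichlet conditions, $-2\Delta-\mathcal E\ge cb^{-2}$. So the maximum principle holds for $-2\Delta+v-\mathcal E$ on $B_b$ and on smaller balls.

Let $\varphi_v>0$ minimize $\int_{B_b}2|\nabla\varphi|^2+(v-\mathcal E)\varphi^2$ subject to $\varphi=1$ on $\partial B_b$. It is radial and decreases pointwise as $v$ increases. Let $\mathcal D(v)$ be the minimum minus its value for $v=0$. The derivative of $\mathcal D$ in the direction $w$ is $\int w\varphi_v^2$.

The minimizer $j$ for $v=0$ is a multiple of $\sin(\sqrt{\mathcal E/2}\,|x|)/|x|$, and $1\le j^2\le1+\mathcal Eb^2$. Substituting $\varphi=jf$ gives $\mathcal D(v)=\min_f\int j^2(2|\nabla f|^2+vf^2)$. The variational formula for the scattering length [13, App. C] then gives
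$$\frac{8\pi\mathfrak a(v)}{1-\mathfrak a(v)/b}\le\mathcal D(v)\le(1+\mathcal Eb^2)\frac{8\pi\mathfrak a(v)}{1-\mathfrak a(v)/b}.\tag{10}$$

In particular $\mathcal D(v_0+w_1)\le\mathcal D(v_0+w_2)$. By the implicit function theorem there is a non-increasing $C^1$ function $s:[0,1]\to[0,1]$, with $s(0)=1$, such that $\mathcal D$ is constant along
$$v^t=v_0+tw_1+s(t)w_2 .$$
Writing $\varphi^t=\varphi_{v^t}$, this means
$$\int(w_1+s'w_2)(\varphi^t)^2=0.\tag{11}$$

Lemma 2 applies to every $v^t$; under the second alternative, (10) gives $\mathfrak a(v^t)\ge1/2$. Apply Lemma 1 with $k=2$ and $\delta=\rho^{10}e^{-\beta\mu_+}$. For large $C_1$ we get
$$(-2\Delta+v^t-\mathcal E)\bar u\le2\delta,\qquad\delta\sup\bar u\le C\rho^8 .$$

Let $h=\min_{r_0\le|x|\le b}\bar u/\varphi^t$, attained at radius $r_*$. Then $h\le\bar u(b)$. Let $R_t=(-2\Delta+tw_1-\mathcal E)^{-1}$ with Dirichlet conditions on $B_b$, and put $e_t=2\delta R_t1\ge0$. The maximum principle on $B_{r_*}$ and the definition of $h$ give
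$$\bar u\le h\varphi^t+e_t\ \text{ on }\operatorname{supp}w_1,\qquad\bar u\ge h\varphi^t\ \text{ on }\operatorname{supp}w_2 .$$
Using (11) and $s'\le0$,
$$-2\frac d{dt}p_L(v^t)=\int(w_1+s'w_2)\bar u^2\le\int w_1(2h\varphi^te_t+e_t^2).$$

The right side is small after integration in $t$, however large $w_1$ is. Indeed, $\varphi^t\le\varphi_{tw_1}$ and $\partial_tR_t=-R_tw_1R_t$, so
$$\int_0^1\!\!\int w_1(\varphi^t)^2\le\mathcal D(w_1)\le Cb,\qquad\int_0^1\!\!\int w_1e_t^2\le4\delta^2\langle1,R_01\rangle\le C\delta^2b^5 .$$
Since $b\le\rho^{-1/2}$, Cauchy–Schwarz gives
$$p_L(v^0)-p_L(v^1)\le C(\rho^8b^3+\rho^{20}b^5)\le\rho^4.$$
Finally $v^0=v_0+w_2$ and $v^1\ge v_0+w_1$. ∎

## 3. The upper bound: proof of (a)

Choose $b=\tau^{1/6}\rho^{-1/3}$. Then $b\to\infty$ and $\mathcal Eb^2\to0$ as $\rho\to0$. Let
$$v=v_0+w_2,\qquad v_0=\rho^21_{|x|\le2},\qquad w_2=\lambda b^{-3}1_{b/2\le|x|\le b}.$$
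In this section $\omega$ and $g$ refer to $v$. For bounded $\lambda$ we have $\omega\le(8\pi|\cdot|)^{-1}*v\le C/b$. We can therefore choose $\lambda\le C$ so that
$$\mathfrak a':=\mathfrak a(v)=(1+\mathcal Eb^2)(1+2\rho^2).$$
Since $\mathfrak a(v_0+V)\le1+\frac1{8\pi}\int v_0\le1+2\rho^2$, Proposition 3 applies with $w_1=\min(V,n)$ and $r_0=C_0$. Letting $n\to\infty$,
$$p_L(V)\ge p_L(v_0+V)\ge p_L(v)-\rho^4.\tag{12}$$

For the soft potential $v$, quasi-free states are accurate enough, as in [15]. Take a coherent state of density $\rho_z$ in the zero mode. In the other modes take a quasi-free state with $\langle a_p^*a_p\rangle=\gamma(p)$, $\langle a_pa_{-p}\rangle=\alpha(p)$ and entropy density $s$, where $\rho_z+\int\gamma\,\bar dp=\rho$. Wick's rule and the Gibbs variational principle give $\liminf_Lp_L(v)\ge\mu\rho-\mathcal F$, with
$$\mathcal F=\int p^2\gamma\,\bar dp-Ts+\frac12\int v\,\big[\rho^2-\rho_z^2+2\rho_z\check\gamma+\check\gamma^2\big]+\frac12\int v\,(\rho_z+\check\alpha)^2 .$$
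We claim that the state can be chosen so that
$$\mathcal F\le f_{\rm LY}+C\big(\rho\tau^{3/2}b^{-1}+\rho^2\mathcal Eb^2\big)\le f_{\rm LY}+C(\tau\rho)^{4/3}\ell.\tag{13}$$
Let $C_2$ be a large constant.

**Case $\rho_0\le C_2T^2$.** Use the ideal gas state, with $\alpha=0$ and $\rho_z=\rho_0$. Then
$$\mathcal F\le f_0+\tfrac12(2\rho^2-\rho_0^2)\int v,\qquad\int v=8\pi\mathfrak a'+O(1/b).$$
In this case $\rho\le CT^{3/2}$, and $|I(\rho_0)|\le C\tau T^3\le C\tau\rho^2$ by (5). This proves (13).

**Case $\rho_0>C_2T^2$.** Put $B(p)=\rho_0\hat g(p)$. Since $\hat g\ge0$ for $|p|\le1/b$ and $\rho b^2\to0$, we have $B\ge-p^2/4$. Take $\gamma,\alpha$ as in Section 1. They describe the Gibbs state of a Bogoliubov Hamiltonian, so
$$\int\Big[(p^2+B)\gamma+B\alpha+\frac{B^2}{4p^2}\Big]\bar dp-Ts=f_0+\int\big[J(p,B)+Bn(p^2)\big]\bar dp.\tag{14}$$

Let $D=(T+\rho_0)\sqrt{\rho_0}$ and $d=\rho_c-\int\gamma\,\bar dp$. By (4), and because the inverse Fourier transform of $n(p^2)$ is nonnegative,
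$$|d|\le CD,\qquad\|\check\alpha+\rho_0\omega\|_\infty\le CD,\qquad-CD\le\check\gamma+d\le\rho_c .$$
For large $C_2$ we have $\rho_z=\rho_0+d\ge0$, so the state is admissible.

Write $\rho_z+\check\alpha=\rho_0(1-\omega)+(d+\check\alpha+\rho_0\omega)$ and expand the square. This gives
$$\frac12\int v(\rho_z+\check\alpha)^2=4\pi\mathfrak a'\rho_z^2+\int\Big[B\alpha+\frac{B^2}{4p^2}\Big]\bar dp+O(D^2).$$

The square bracket in $\mathcal F$ is $O(\rho\tau^{3/2})$. Replacing $v$ by $g$ in that term therefore costs $O(\rho\tau^{3/2}/b)$. After the replacement, the term equals
$$4\pi\mathfrak a'(\rho^2-\rho_z^2)+\int B\gamma\,\bar dp+\frac12\int g\,\big[(\check\gamma+d)^2-d^2\big],$$
and the last summand is at most $4\pi\mathfrak a'\rho_c^2+CD^2$.

Now use (14), together with $\int Bn(p^2)\,\bar dp\le8\pi\mathfrak a'\rho_0\rho_c$ and $D^2\le\rho\tau^{3/2}/b$. Since $\rho^2+\rho_c^2+2\rho_0\rho_c=2\rho^2-\rho_0^2$, we obtain
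$$\mathcal F\le f_0+4\pi\mathfrak a'(2\rho^2-\rho_0^2)+\int J(p,B(p))\,\bar dp+C\rho\tau^{3/2}/b .$$
Finally,
$$|B(p)-8\pi\rho_0|\le C\rho_0\big(\mathcal Eb^2+\min(b^2p^2,1)\big).$$
By (4), the integral of $J$ differs from $I(\rho_0)$ by at most $C(\rho D\mathcal Eb^2+\tau\rho^2b)$. This proves (13).

**Conclusion.** By (12) and (13),
$$\mu\rho-p(\mu)\le f_{\rm LY}+C(\tau\rho)^{4/3}\ell\qquad(\mu\le40\pi\rho).\tag{15}$$
Apply (15) with $2\rho$ in place of $\rho$, at $\mu=40\pi\rho$. Since $f_0$ is non-increasing in the density, at this $\mu$ we get
$$\mu\rho-p(\mu)\le f_0(\rho)-8\pi\rho^2+o(\rho^2).$$
On the other hand $\mu_0\rho-p(\mu_0)\ge f_0(\rho)$, because $V\ge0$. By concavity in $\mu$,
$$f=\sup_{\mu\le40\pi\rho}(\mu\rho-p(\mu)).\tag{16}$$
Together, (15) and (16) prove (a). ∎

## 4. Low temperatures: proof of (c)

The upper bound follows from (a) and (7). For the lower bound we compare with hard spheres.

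Take $b=2C_0$ and $r_0=(1-\rho)/(1+\mathcal Eb^2)$. Choose $V_n=\min(V,n)$ with $\mathfrak a(V_n)\ge1-\rho$, and put
$$v_0=V_n1_{|x|\le r_0},\qquad w_2=V_n-v_0,\qquad w_1=n'1_{|x|\le r_0}.$$
Proposition 3 applies because $\mathfrak a(v_0+w_1)\le r_0$. Letting $n'\to\infty$ gives $p_L(V)\le p_L(V_{\rm hs})+\rho^4$ for $\mu\le40\pi\rho$, where $V_{\rm hs}$ is the hard core of radius $r_0$. By (16) for $V_{\rm hs}$,
$$f\ge f_{\rm hs}-\rho^4 .$$

Now apply (1) to $V_{\rm hs}$, with a slightly larger $\nu<\eta/3$. By (5) and (7), replacing the scattering length $r_0=1-O(\tau\ell)$ by $1$ changes $f_{\rm LHY}$ by $O(\rho^2\tau\ell+\tau^3)$. This is smaller than the error in (c). ∎

## 5. Removing high momenta

In Sections 5 and 6 we assume $\rho^{1-\nu}\le T\le C_0\rho^{2/3}$, so that $\rho^{-\nu}\le\theta\le C\rho^{-1/3}$. It suffices to prove (b) for bounded $V$, since $V\ge\min(V,n)$ and no constant below depends on $\|V\|_\infty$. Now $\omega$ and $g$ refer to $V$. Set
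$$\Lambda=T^{1/2}\ell,\qquad M=\rho\ell^6.$$
Then $\Lambda^3\le C\rho\ell^3\ll M\ll\Lambda^2$.

Let $Q_\Lambda=\frac{2\pi}L\mathbb Z^3\cap[-\Lambda,\Lambda]^3$. Split $a(x)=\psi(x)+\xi(x)$, where $\psi$ contains the modes in $Q_\Lambda$. Put $\sigma_0=[\psi(x),\psi(x)^*]\le C\Lambda^3$.

For the low modes we use coherent states $|\mathbf z\rangle$, $\mathbf z\in\mathbb C^{Q_\Lambda}$, and write
$$\phi(x)=L^{-3/2}\sum_{k\in Q_\Lambda}z_ke^{ikx},\qquad\operatorname{Op}(F)=\int F(\mathbf z)\,|\mathbf z\rangle\langle\mathbf z|\prod_k\frac{d^2z_k}\pi .$$
We use the standard rules
$$\operatorname{Op}(F)^*\operatorname{Op}(F)\le\operatorname{Op}(|F|^2),\quad a_k\operatorname{Op}(F)=\operatorname{Op}(z_kF),\quad a_k^*\operatorname{Op}(F)=\operatorname{Op}\big((\bar z_k-\partial_{z_k})F\big).\tag{17}$$

Fix a smooth $\chi:[0,\infty)\to(0,1]$ with $\chi=1$ on $[0,1]$ and $\chi(s)=1/s$ for $s\ge2$. For $z\in\mathbb C$ define
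$$r(z)=z^2\chi(|z|^2/M),\qquad q=(\bar z-\sigma_0\partial_z)r,\qquad w=(\bar z-\sigma_0\partial_z)^2r .$$
Since $|\nabla^jr|\le C_jM(M+|z|^2)^{-j/2}$, we have
$$|r|+|\nabla q|+|\nabla^2w|\le CM,\qquad w=|z|^4\chi(|z|^2/M)+O(\sigma_0M).\tag{18}$$
The function $w$ is real and radial, and it equals $|z|^4-4\sigma_0|z|^2+2\sigma_0^2$ for $|z|^2\le M$.

**Proposition 4.** *With $\varepsilon=CM^2/\Lambda^4$, on sectors with $N\le2\rho L^3$ particles,*
$$H\ge(1-\varepsilon)\sum_{k\in Q_\Lambda}k^2a_k^*a_k+\sum_{k\notin Q_\Lambda}\Big(\Lambda k^2+\frac{\Lambda^2}5\Big)a_k^*a_k+4\pi\operatorname{Op}\Big(\int w(\phi)\Big)-CM^2\Lambda L^3 .$$

*Proof.* Let $R(x)=\operatorname{Op}(r(\phi(x)))$. This is a bounded substitute for $\psi(x)^2$. It has norm at most $CM$ and commutes with $\xi$ and $\xi^*$.

By (17), $R=\psi^2G$ with $G=\operatorname{Op}(\chi(|\phi(x)|^2/M))$. The symbol of $G$ is a radial function of a single mode. So $G$ is a function of $\psi(x)^*\psi(x)$, and $0\le G\le1$. Consequently
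$$R^*R\le\psi^{*2}R=\operatorname{Op}(w(\phi(x))),\qquad\psi^*R=\operatorname{Op}(q(\phi(x))).\tag{19}$$

Fix a unit vector $\Psi$. For operator-valued functions write $(A,B)=\int\langle A(x)\Psi,B(x)\Psi\rangle\,dx$ and $\|A\|^2=(A,A)$. Put
$$N_>=\|\xi\|^2,\qquad\mathcal K=\Big\langle\operatorname{Op}\int|\nabla\phi|^2\Big\rangle_\Psi=\sum_{k\in Q_\Lambda}k^2\big(\|a_k\Psi\|^2+1\big).$$

In the spirit of [4], we expand the nonnegative quantity
$$\frac12\iint V(x-y)\,\big\|\big[a(y)a(x)-(1-\omega(x-y))R(x)\big]\Psi\big\|^2dx\,dy .$$
This bounds the potential energy from below by
$$\operatorname{Re}\,(R,(g*a)a)-\tfrac12\|R\|^2\int g(1-\omega).\tag{20}$$
With $\tilde\psi=g*\psi-8\pi\psi$, decompose
$$(g*a)a=8\pi\psi^2+\tilde\psi a+\psi\,(8\pi\xi+g*\xi)+\xi\,(g*\xi).$$
We estimate the last three terms.

*Second term.* Since $|\hat g(k)-8\pi|\le Ck^2$, the symbol $\tilde\phi$ of $\tilde\psi$ satisfies $\int|\tilde\phi|^2\le C\Lambda^2\int|\nabla\phi|^2$. By (17), $\tilde\psi^*R$ has symbol $\overline{\tilde\phi}\,r+O(\Lambda^5M^{1/2})$. Using $\mathcal K\ge c\Lambda^5L^3$ and $\Lambda^3\le M$, we get $\|\tilde\psi^*R\|^2\le CM^2\Lambda^2\mathcal K$. Hence
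$$|(R,\tilde\psi a)|\le CM\Lambda\sqrt{\mathcal KN}\le M^2\Lambda^{-4}\mathcal K+C\Lambda^6N .$$

*Third term.* As a function of $x$, $(8\pi\xi+g*\xi)(x)\Psi$ has only frequencies $|k|>\Lambda$. By (17)–(19), $\|\nabla_x(\psi^*R)\|^2\le CM^2\mathcal K$. Plancherel's identity gives
$$|(\psi^*R,8\pi\xi+g*\xi)|\le CM\Lambda^{-1}\sqrt{\mathcal KN_>}\le\tfrac14\Lambda^2N_>+CM^2\Lambda^{-4}\mathcal K .$$

*Fourth term.* Put
$$y(k)=\frac1{1-\Lambda}\Big[\frac1{k^2+\Lambda^2}+\frac{10\Lambda^2}{(k^2+\Lambda^2)^2}\Big].$$
For $|k|\ge\Lambda$ the bracket is at least $(k^2-\frac23\Lambda^2)^{-1}$, so $1/y(k)\le(1-\Lambda)k^2-\Lambda^2/2$. With $Z_k=L^{-3/2}\int e^{-ikx}\xi(x)^*R(x)\Psi\,dx$, we have
$$|(R,\xi(g*\xi))|=\Big|\sum_{k\notin Q_\Lambda}\hat g(k)\langle Z_k,a_k\Psi\rangle\Big|\le\sum_{k\notin Q_\Lambda}\frac{\|a_k\Psi\|^2}{y(k)}+\sum_k\frac{\hat g(k)^2y(k)}4\|Z_k\|^2 .$$

Let $\Xi(x)=\frac14L^{-3}\sum_k\hat g(k)^2y(k)e^{ikx}$. It is nonnegative, because $g$ and the Yukawa kernel are. Thus $\|\Xi\|_1\le C\Lambda^{-2}$. For large $L$ we also have $\Xi(0)\le\frac12\int g\omega+C\Lambda$.

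Normal ordering the $\xi$'s, whose commutator is a projection in momentum space, bounds the last sum by
$$\Xi(0)\|R\|^2+\iint\Xi(x-x')\,\|R(x)\xi(x')\Psi\|\,\|R(x')\xi(x)\Psi\|\,dx\,dx'\le\Xi(0)\|R\|^2+CM^2\Lambda^{-2}N_> .$$

*Summation.* The total coefficient of $-\|R\|^2$, including the one in (20), is at most $\frac12\int g+C\Lambda=4\pi+C\Lambda$. By (19),
$$8\pi(R,\psi^2)-4\pi\|R\|^2\ge4\pi\Big\langle\operatorname{Op}\int w(\phi)\Big\rangle_\Psi.$$
Add the kinetic energy, and use $\|R\|^2\le CM^2L^3$, $\Lambda^6\rho\le M^2\Lambda$ and $M\ll\Lambda^2$. ∎

## 6. The classical field: proof of (b)

### Step 1. Reduction to a Gaussian integral

Put
$$m=|\mu_0|+\rho^{10},\qquad e_k=(1-\varepsilon)k^2+m,\qquad c_k=\frac1{1-e^{-\beta e_k}}\le1+\frac{2T}{k^2},$$
and let $\rho'=L^{-3}\sum_{Q_\Lambda}(c_k-1)$. For large $L$,
$$\rho'=\rho-\rho_0+O(\varepsilon T^{3/2}+\rho^4),\qquad\frac T{L^3}\sum_{Q_\Lambda}\log(1-e^{-\beta e_k})-m\rho\ge f_0-C\varepsilon T^{5/2}-\rho^4.\tag{21}$$
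Indeed, the factor $1-\varepsilon$ rescales the ideal gas integrals by $(1-\varepsilon)^{-3/2}$. The cutoff changes them by $O(e^{-c\ell^2})$, and the extra mass by $O(\rho^5)$.

Let $\mu_1=8\pi(\rho_0+2\rho')$ and $U_*=4\pi(\rho_0^2+2\rho_0\rho'+2\rho'^2)$. Define
$$U(z)=4\pi w(z)-\mu_1(|z|^2-\sigma_0)+U_* .$$
Let $\sigma=\sigma_0+\rho'\le C\rho\ell^3$. Then $|\nabla^2U|\le CM$, and a direct computation gives
$$U(z)=P_\sigma(|z|^2)\ \text{ for }|z|^2\le M,\qquad P_\sigma(s):=4\pi\big[(s-\rho_0-2\sigma)^2-2\sigma(\rho_0+\sigma)\big].\tag{22}$$

Add $(m-\mu_1)(\mathcal N-N)=0$ to Proposition 4. On the $N$-particle sector this gives
$$H\ge\Big[\sum_{Q_\Lambda}e_ka_k^*a_k+\operatorname{Op}\int U(\phi)\Big]+\sum_{k\notin Q_\Lambda}\Big(\Lambda k^2+\frac{\Lambda^2}6\Big)a_k^*a_k+(\mu_1-m)N-(U_*+CM^2\Lambda)L^3 .$$
Bound the partition function of the right side by its trace over the whole Fock space, which factorizes. The high modes contribute at least $-\rho^4$ to the free energy density, because $\beta\Lambda^2=\ell^2$.

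For the low modes we argue as in [16]. Relative entropy decreases under the coherent state measurement. This measurement sends the Gibbs state of $\sum e_ka_k^*a_k$ to the law $\mathbb E$ of independent centered complex Gaussians with $\mathbb E|z_k|^2=c_k$. By the quantum and classical Gibbs variational principles, the interaction therefore adds at least
$$\Phi:=-TL^{-3}\log\mathbb E\,e^{-\beta\int U(\phi)}$$
to the free energy density.

If $\rho'=\rho-\rho_0$, then $\mu_1\rho-U_*=4\pi(2\rho^2-\rho_0^2)$. With (21) we conclude
$$f\ge f_0+4\pi(2\rho^2-\rho_0^2)+\liminf_L\Phi-CM^2\Lambda.\tag{23}$$

### Step 2. Integrating out the intermediate modes

Set
$$K=\rho^{1/2}\theta^{1/10}.$$
Then $M\ll K^2\ll T$ and $TK\ll\rho$. Write $\phi=\phi_<+\phi_>$, where $\phi_<$ contains the modes in $Q_K$, and put
$$\sigma_1=L^{-3}\sum_{Q_K}c_k\le CTK,\qquad\rho_1=\rho_0+2\sigma_1 .$$
Define
$$W(z)=\mathbb E\,U(z+\phi_>(0))+8\pi\rho_1\sigma_1+\rho^4,\qquad F(s)=\begin{cases}s-\rho_1,&s\le\rho_1,\\2\sqrt{\rho_1}(\sqrt s-\sqrt{\rho_1}),&s\ge\rho_1.\end{cases}$$
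We claim that
$$W(z)\ge4\pi F(|z|^2)^2,\qquad|\nabla W|^2\le CMW.\tag{24}$$

The variance of $\phi_>(0)$ is $\sigma-\sigma_1$, so Wick's rule gives $\mathbb EP_\sigma(|z+\phi_>(0)|^2)=P_{\sigma_1}(|z|^2)$. There are two regions.

- If $|z|^2\le M/4$, leaving the region in (22) has probability $O(e^{-c\ell^3})$. Thus $W\ge4\pi(|z|^2-\rho_1)^2\ge4\pi F^2$.
- If $|z|^2\ge M/4$, then $|\phi_>(0)|\le|z|/2$ with probability at least $1/2$. So (18) gives $W\ge cM|z|^2\ge16\pi\rho_1|z|^2\ge4\pi F^2$.

The second inequality in (24) holds for every nonnegative function whose Hessian is bounded by $CM$.

We use the following consequence of the Bakry–Émery criterion [17]. If $G$ is a function of standard real Gaussian variables and $\nabla^2G\ge-\frac12$, then
$$\log\mathbb Ee^{-G}+\mathbb EG\le\mathbb E|\nabla G|^2.\tag{25}$$
Indeed, the left side is the entropy of the Gaussian measure relative to its tilt by $e^{-G}$. The tilted measure is $\frac12$-uniformly log-concave, and (25) is its logarithmic Sobolev inequality.

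Fix $\phi_<$ and take $G=\beta\int U(\phi_<+\phi_>)$. Since $c_k\le CT/K^2$ outside $Q_K$, its Hessian in standardized variables is at least $-CM/K^2\ge-\frac12$. Let $\mathcal C(x)=L^{-3}\sum_{Q_\Lambda\setminus Q_K}c_ke^{ikx}$ be the covariance of $\phi_>$, which is real. Then
$$|\nabla G|^2=\frac{\beta^2}2\iint\mathcal C(x-x')\,\nabla U(\phi(x))\cdot\nabla U(\phi(x'))\,dx\,dx' .$$
The mean of $\nabla U(\phi(x))$ is $\nabla W(\phi_<(x))$. Since $\nabla U$ is $CM$-Lipschitz, Gaussian interpolation bounds the covariance of the two factors by $CM^2|\mathcal C(x-x')|$. Moreover $\int\mathcal C^2\le C(T^2/K+\Lambda^3)$. Hence
$$T\,\mathbb E|\nabla G|^2\le\frac C{K^2}\int|\nabla W(\phi_<)|^2+CL^3M^2\Big(\frac TK+\frac{\Lambda^3}T\Big).$$
Together with (24) and (25), this gives
$$\Phi\ge-\frac T{L^3}\log\mathbb E\,e^{-\beta\lambda_1\int F(|\phi_<|^2)^2}-8\pi\rho_1\sigma_1-CM^2\Big(\frac TK+\frac{\Lambda^3}T\Big),\tag{26}$$
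where $\lambda_1=4\pi(1-CM/K^2)$.

Write $|Q_K|=n^3$ and $h=L/n$, and let $x_j$ run over the grid of spacing $h$. The values $\phi_<(x_j)$ are linear coordinates on $\mathbb C^{Q_K}$. Put $s_j=|\phi_<(x_j)|^2$.

The integral in (26) is the average of the Riemann sums over all translates of this grid. By Jensen's inequality and translation invariance, the first term in (26) is at least $\Gamma(\lambda_1)$, where
$$\Gamma(\lambda)=-TL^{-3}\log\mathbb E\exp\Big(-\beta\lambda h^3\sum_jF(s_j)^2\Big)\ge0 .$$

### Step 3. The lowest modes

**Lemma 5.** *For large $L$,*
$$\Gamma(\lambda_1)\ge2\lambda_1\rho_1\sigma_1-\tfrac{16\sqrt\pi}3T\rho_0^{3/2}-C\rho^{1/2}(TK)^{3/2}-CT\rho^{3/2}(\varepsilon+K^2/T).$$

*Proof.* If $\rho_0\le TK$, then $\rho_1\sigma_1\le C(TK)^2$ and the claim follows from $\Gamma\ge0$. Assume $\rho_0>TK$. Then $m=\rho^{10}$ and
$$\delta:=(TK/\rho_1)^{1/2}\le1 .$$
Let $d_k=T/c_k=T(1-e^{-\beta e_k})$. For $0\le\lambda\le\lambda_1$, let $\langle\cdot\rangle$ be the probability measure proportional to $e^{-\beta\mathcal S}$, where
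$$\mathcal S=\mathcal T+\lambda h^3\sum_jF(s_j)^2,\qquad\mathcal T=\sum_{Q_K}d_k|z_k|^2 .$$
It is invariant under grid translations, and $\Gamma'(\lambda)=\langle F^2\rangle$, with $F$ evaluated at any site. We will prove
$$\langle F^2\rangle\ge\frac{1-C\delta}{L^3}\sum_{p\in Q_K\setminus\{0\}}\frac{2T\rho_1}{d_p+\zeta+4\lambda\rho_1},\qquad\zeta=C\delta^2K^2.\tag{27}$$
The right side is at most $2\rho_1\sigma_1$. We may therefore assume $\langle F^2\rangle\le2\rho_1\sigma_1\le C\delta^2\rho_1^2$.

*One-site estimates.* The function $s\partial_sF$ equals $\rho_1+F$ for $s\le\rho_1$ and $\rho_1+F/2$ for $s\ge\rho_1$. Also $s\le\rho_1+|F|+F^2/(4\rho_1)$. Hence
$$\langle s\partial_sF\rangle\ge(1-C\delta)\rho_1,\qquad\langle s\rangle\le(1+C\delta)\rho_1,\qquad\langle(s\partial_s)^2F^2\rangle\le2(1+C\delta)\rho_1^2.\tag{28}$$

*Kinetic energy.* Use the Gaussian field shifted by the constant $\sqrt{\rho_1}$ as a trial measure. This gives
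$$\Gamma(\lambda)\le m\rho_1+2\lambda(\rho_1\sigma_1+\sigma_1^2)\le CTK^3.$$
The entropy of $\langle\cdot\rangle$ relative to $\mathbb E$ is at most $\beta L^3\Gamma(\lambda)$, and $\mathbb Ee^{\beta\mathcal T/2}=2^{|Q_K|}$. The entropy inequality yields
$$\langle\mathcal T\rangle\le CTK^3L^3.\tag{29}$$

*Fluctuations.* We use a classical Bogoliubov inequality in the manner of Mermin [18], applied to dilations of the amplitude. For $p\in Q_K$ put
$$A_p=h^3\sum_je^{ipx_j}F(s_j),\qquad D_p=\sum_je^{-ipx_j}s_j\partial_{s_j},$$
where the derivatives are taken at fixed phases. For $p\ne0$ the vector field $D_p$ has divergence $\sum_je^{-ipx_j}=0$. Integration by parts gives
$$\langle D_pA_p\rangle=\beta\langle A_pD_p\mathcal S\rangle,\qquad\langle\bar D_pD_p\mathcal S\rangle=\beta\langle|D_p\mathcal S|^2\rangle.$$
Since $\langle D_pA_p\rangle=L^3\langle s\partial_sF\rangle$, Cauchy–Schwarz implies
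$$\langle|A_p|^2\rangle\ge\frac{TL^6\langle s\partial_sF\rangle^2}{\langle\bar D_pD_p\mathcal S\rangle}.\tag{30}$$

The operator $\bar D_pD_p$ multiplies $\overline{\phi_<(x_i)}\phi_<(x_j)$ by $\frac12(1+\cos p\cdot(x_i-x_j))$. Thus
$$\bar D_pD_p\mathcal T=\sum_k\tfrac14(2d_k+d_{k+p}+d_{k-p})|z_k|^2,$$
where $k\pm p$ are reduced periodically into $Q_K$.

As a function on $\mathbb R^3$, $d_k$ is radially increasing, so this reduction can only decrease it. It also has the form $d_0+\int(1-\cos k\cdot x)\,d\pi(x)$ with a positive Gaussian measure $\pi$. Therefore $d_{k+p}+d_{k-p}\le2d_k+2d_p$. With (28) and (29),
$$L^{-3}\langle\bar D_pD_p\mathcal S\rangle\le CTK^3+\tfrac12d_p\langle s\rangle+\lambda\langle(s\partial_s)^2F^2\rangle\le(1+C\delta)\frac{\rho_1}2(d_p+\zeta+4\lambda\rho_1).$$
Now (27) follows from (28), (30) and Parseval's identity $\langle F^2\rangle=L^{-6}\sum_p\langle|A_p|^2\rangle$.

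*Integration in $\lambda$.* Put $t=4\lambda_1\rho_1\le16\pi\rho_1$. Integrating (27) gives
$$\Gamma(\lambda_1)\ge\frac T{2L^3}\sum_{p\in Q_K\setminus\{0\}}\log\Big(1+\frac t{d_p+\zeta}\Big)-C\delta\rho_1TK .$$
The function $\Theta(x)=x-\log(1+x)$ is nonnegative and increasing, so
$$\log\Big(1+\frac t{d_p+\zeta}\Big)\ge\frac t{d_p}-\frac{t\zeta}{d_p(d_p+\zeta)}-\Theta\Big(\frac t{d_p}\Big).$$
On $Q_K$ we have $d_p\ge(1-\varepsilon-2K^2/T)p^2$. As $L\to\infty$, the three terms contribute as follows.

- The first gives $2\lambda_1\rho_1\sigma_1$.
- The second costs at most $CT\rho_1\sqrt\zeta\le C\delta\rho_1TK$.
- Since $\int_{\mathbb R^3}\Theta(t/p^2)\,\bar dp=t^{3/2}/(6\pi)$, the third costs at most $\frac{16\sqrt\pi}3T\rho_1^{3/2}(1+C\varepsilon+CK^2/T)$.

Finally, both $\delta\rho_1TK$ and $T(\rho_1^{3/2}-\rho_0^{3/2})$ are at most $C\rho^{1/2}(TK)^{3/2}$, using $T\le K$. ∎

### Step 4. Collecting the errors

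We have $(8\pi-2\lambda_1)\rho_1\sigma_1\le CM^2T/K$. Combining (23), (26), Lemma 5 and (6),
$$f\ge f_{\rm LY}-C\Big[\frac{M^2T}K+\frac{M^2\Lambda^3}T+\rho^{1/2}(TK)^{3/2}+T\rho^{3/2}\Big(\varepsilon+\frac{K^2}T\Big)\Big].$$
After division by $T\rho^{3/2}$, the four terms are bounded by constants times
$$\ell^{12}\theta^{-1/10},\qquad\ell^{15}\theta^{-1/2},\qquad\rho^{1/4}\theta^{13/20},\qquad\theta^{-4/5}.$$
Since $\rho\le C\theta^{-3}$ and $\theta\ge\rho^{-\nu}$, each is at most $C\ell^{12}\theta^{-1/10}$. This proves (b). ∎

## 7. Proof of (2) and (3)

Fix a small $\eta$ for which (1) holds for hard spheres, and put $\nu=\eta/4$ and $\kappa=\nu/11$.

The upper bound in (2) follows from (a), because $\theta^{1/3}Y^{1/6}\le CY^{1/18}$. The lower bound follows from (c) and (7) when $T\le\rho^{1-\nu}$, and from (b) otherwise.

When $T$ is comparable to $\rho^{2/3}$, $\theta$ is comparable to $\rho^{-1/3}$. Then (a), (b) and (6) give (3). ∎

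## References

1. S. Fournais, L. Junge, T. Girardot, L. Morin, M. Olivieri, A. Triay, *The free energy of dilute Bose gases at low temperatures interacting via strong potentials*, arXiv:2408.14222.
2. F. Haberberger, C. Hainzl, P. T. Nam, R. Seiringer, A. Triay, *The free energy of dilute Bose gases at low temperatures*, arXiv:2304.02405.
3. F. Haberberger, C. Hainzl, B. Schlein, A. Triay, *Upper bound for the free energy of dilute Bose gases at low temperature*, arXiv:2405.03378.
4. S. Fournais, J. P. Solovej, *The energy of dilute Bose gases*, Ann. of Math. 192 (2020); part II, Invent. Math. 232 (2023).
5. G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein, arXiv:2603.13084 (hard spheres) and arXiv:2609.25314 (general potentials).
6. H.-T. Yau, J. Yin, J. Stat. Phys. 136 (2009); for the third order, M. Brooks, J. Oldenburg, D. Saint Aubin, B. Schlein, arXiv:2506.04153.
7. R. Seiringer, *Free energy of a dilute Bose gas: lower bound*, Commun. Math. Phys. 279 (2008).
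8. J. Yin, *Free energies of dilute Bose gases: upper bound*, J. Stat. Phys. 141 (2010).
9. G. Basti, C. Boccato, S. Cenatiempo, A. Deuchert, *A new upper bound on the specific free energy of dilute Bose gases*, arXiv:2507.20877.
10. C. Boccato, A. Deuchert, D. Stocker, arXiv:2305.19173; M. Caporaletti, A. Deuchert, arXiv:2310.12314.
11. T. D. Lee, C. N. Yang, Phys. Rev. 112 (1958); T. D. Lee, K. Huang, C. N. Yang, Phys. Rev. 106 (1957).
12. D. Ruelle, *Statistical Mechanics: Rigorous Results* (1969); D. W. Robinson, *The Thermodynamic Pressure in Quantum Statistical Mechanics* (1971).
13. E. H. Lieb, R. Seiringer, J. P. Solovej, J. Yngvason, *The Mathematics of the Bose Gas and its Condensation* (2005).
14. M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, Phys. Rev. A 16 (1977).
15. L. Erdős, B. Schlein, H.-T. Yau, Phys. Rev. A 78 (2008); M. Napiórkowski, R. Reuvers, J. P. Solovej, *The Bogoliubov free energy functional II*, Commun. Math. Phys. 360 (2018).
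16. M. Lewin, P. T. Nam, N. Rougerie, *Derivation of nonlinear Gibbs measures from many-body quantum mechanics*, J. Éc. polytech. Math. 2 (2015).
17. D. Bakry, M. Émery, *Diffusions hypercontractives*, Séminaire de Probabilités XIX (1985).
18. N. D. Mermin, *Absence of ordering in certain classical systems*, J. Math. Phys. 8 (1967).
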